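\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}

\title{Real density of rational points on Kummer surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mazur conjectured that if the rational points of a smooth variety are Zariski dense, then their closure in the real locus is a union of connected components. For Kummer surfaces of products of elliptic curves this is a theorem of Kuwata--Wang and Gvirtz-Chen. We prove it for the Kummer surface of every abelian surface that is principally polarised or has geometric Picard number one. For Jacobians and in Picard number one we show that rational points are always dense, over any number field and at all archimedean places at once. Moreover, we prove the corrected form of the conjecture for all quartic surfaces with sixteen nodes and for all Kummer surfaces of $2$-coverings of genus $2$ Jacobians, together with a $p$-adic refinement. All results are unconditional.
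\end{abstract}
\maketitle

\section{Introduction}
Little is known about the position of the rational points of a variety inside its real locus. Mazur conjectured that if $X$ is a smooth variety over $\QQ$ and $X(\QQ)$ is Zariski dense, then the closure of $X(\QQ)$ in $X(\RR)$ is a union of connected components \cite[Conjecture 1]{Ma92}. Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer found a counterexample and proposed the following \emph{corrected conjecture} \cite[Conjecture 4]{CSS}: if the rational points on a connected component $U$ of $X(\RR)$ are Zariski dense in $X$, then they are dense in $U$. The two statements agree when $X(\RR)$ is connected.

Kummer surfaces have been a test case from the start, see \cite[\S 8]{Ma92}. For the Kummer surface $\Km(A)$ of a product $A$ of two elliptic curves, the conjecture was proved by Kuwata and Wang \cite{KW} apart from two pairs of $j$-invariants, and by Gvirtz-Chen \cite{Gv} in general. Some twisted forms of these surfaces are treated in \cite{Hu}, and $p$-adic density for squares of elliptic curves in \cite{Pa,KNS}. All these surfaces have genus one fibrations over $\QQ$. The standard tool is to move a point alternately along two such fibrations, as in \cite{LML,SD}.

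When $A$ is the Jacobian of a genus $2$ curve, there is in general no genus one fibration over the ground field. Gvirtz-Chen and Huang \cite{GH} proved that $\Km(A)$ nevertheless has the Hilbert property, so its rational points are Zariski dense. The difficulty with the real topology is twofold. Firstly, the multiples of a non-torsion rational point on a simple abelian surface might fill only finitely many circles. Transcendence theory rules out such behaviour for groups of rank at least $3$ \cite{Wa}, but it is an open problem in rank one. Secondly, the exceptional curves cut the real locus into as many as eight regions, and the group law does not carry density from the regions around the origin to the others.

Our first result is the following. For a number field $k$ we write $k_\infty=k\otimes_\QQ\RR$, so that $X(k_\infty)=\prod_{v\mid\infty}X(k_v)$.

\begin{thm}[Thm \ref{thm:jac} and Thm \ref{thm:rankone}]\label{thm:A}
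Let $A$ be an abelian surface over a number field $k$. Assume that $A$ is the Jacobian of a genus $2$ curve, or that $A$ has geometric Picard number one. Then $\Km(A)(k)$ is dense in $\Km(A)(k_\infty)$.
\end{thm}

There is no assumption on the Weierstrass points, on the $2$-torsion or on the degree of the polarisation. The idea is to present the same K3 surface as a Kummer surface in two ways, both defined over $k$. Each presentation spreads density over the regions cut out by its own sixteen curves, and so carries it across the sixteen curves of the other one.

\begin{cor}[Cor \ref{cor:pp}]
Mazur's conjecture holds for the Kummer surface of every principally polarised abelian surface over $\QQ$.
\end{cor}

We also treat the surfaces $\Km(Y)$ attached to $2$-coverings $Y$ of $A$, see \cite{HS}. On these surfaces none of the exceptional curves need be defined over the ground field, so we have to start from a single point.

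\begin{thm}[Thm \ref{thm:twoconf}, Prop \ref{prop:tropes} and Prop \ref{prop:pell}]\label{thm:B}
Let $X$ be one of the following K3 surfaces over $\QQ$:
\begin{enumerate}
\item the minimal resolution of a quartic surface with sixteen nodes over $\overline\QQ$;
\item $\Km(Y)$, where $Y$ is a $2$-covering of the Jacobian of a genus $2$ curve;
\item $\Km(Y)$, where $Y$ is a $2$-covering of a $(1,d)$ polarised abelian surface of geometric Picard number one, $4\nmid d$ and $2d$ is not a square (for example, $d$ is odd).
\end{enumerate}
Then there is a proper Zariski closed subset $Z\subset X$ with the following property. For every $P\in X(\QQ)\setminus Z$ and every finite set of primes $S$, the closure of $X(\QQ)$ in $X(\RR)\times\prod_{p\in S}X(\QQ_p)$ contains $U\times W$, where $U$ is the connected component of $P$ and $W$ is a neighbourhood of $P$. In particular, the corrected conjecture holds for $X$.

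Moreover, the closure of $X(\QQ)$ in $X(\RR)$ is a union of connected components and finitely many points, provided that in (1) and (2) the associated genus $2$ curve is not bielliptic over $\overline\QQ$.
\end{thm}

The proof avoids the transcendence problem. We do not exclude that the multiples of $P$ fill a circle. We show instead that, away from finitely many curves, an arc cannot be a straight line for both abelian surfaces.

The second Kummer structure comes from symmetric curves through $2$-torsion points. For Jacobians it is given by the classical tropes. Its arithmetic goes back to Cassels and Flynn \cite[Ch.~16]{CF}, and its odd multiplication maps are used in \cite{GH} to produce rational curves. In case (3) we pull back a curve with one very singular point, which is due to Bauer and Szemberg \cite{BS,Bau} and was used to build Kummer structures over $\CC$ by Roulleau and Sarti \cite{RS}. For even $d$ we use a finite Fourier transform. This can be seen as an equivariant version of the theorem of Gritsenko and Hulek \cite{GrH} that a general polarised abelian surface and its dual have isomorphic Kummer surfaces.

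Section \ref{sec:prel} contains the facts we need about sixteen disjoint rational curves, archimedean points and symmetric divisors. In Section \ref{sec:two} we prove the density results for any K3 surface with two Kummer structures. The second structure is constructed in Section \ref{sec:pp} for principal polarisations, in Section \ref{sec:pell} for case (3) above, and in Section \ref{sec:even} for even $d$, where we also list the cases that remain open.

\section{Preliminaries}\label{sec:prel}
Throughout, $k$ is a number field and $X$ is a K3 surface over $k$. We assume that $X(k)\neq\emptyset$, since otherwise there is nothing to prove. A bar denotes base change to an algebraic closure, and components of divisors are always geometric. For standard facts on K3 surfaces we refer to \cite{Huy}.

\subsection{Nikulin configurations}
A \emph{Nikulin configuration} on $X$ is a divisor $N$, defined over $k$, that is geometrically a sum of sixteen disjoint smooth rational curves. It is the only effective divisor in its class. By Nikulin's theorem \cite{Ni}, the class of $N$ is divisible by $2$ in $\Pic\overline X$, and the double cover branched along $N$ is an abelian surface blown up at the sixteen fixed points of $-1$.

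As $\Pic\overline X$ is torsion free and $X(k)\ne\emptyset$, half of $N$ lies in $\Pic X$, so the cover can be defined over $k$. We obtain a torsor $Y$ under an abelian surface $A$ over $k$, an involution $\iota$ of $Y$ with $\iota(y+a)=\iota(y)-a$, and an \'etale double cover
\[
\pi\colon Y^\circ\to X\setminus N,\qquad Y^\circ=Y\setminus\operatorname{Fix}(\iota).
\]
The Picard numbers satisfy $\rho(\overline X)=16+\rho(\overline A)$. When $X=\Km(A)$ and $N$ is the exceptional divisor, we take $Y=A$ and write $N=\sum_{x\in A[2]}E_x$. Note that $E_0\simeq\PP^1_k$.

Define $\delta\colon Y\to A$ by $\delta(y)=y-\iota(y)$. Then $\delta(y+a)=\delta(y)+2a$, so $\delta$ is \'etale of degree $16$, and $\delta^{-1}(0)=\operatorname{Fix}(\iota)$. For $n\in\ZZ$ the map $y\mapsto y+n\delta(y)$ commutes with $\iota$. It descends to a rational self-map of $X$ over $k$,
\begin{equation}\label{eq:mu}
\mu_n(\pi(y))=\pi(y+n\delta(y)),
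\end{equation}
which is regular at $\pi(y)$ whenever $y+n\delta(y)\in Y^\circ$.

We call $\pi(y)$ an \emph{$N$-torsion point} if $\delta(y)$ has finite order. If $\pi(y)\in X(k)$, then $\delta(y)$ has degree at most $2$ over $k$. Hence, by Northcott's theorem, $X(k)$ contains only finitely many $N$-torsion points.

An irreducible curve not contained in $N$, or a non-constant real or $p$-adic analytic arc in $X\setminus N$, is called \emph{$N$-straight} if a non-zero translation invariant $1$-form $\omega$ on $\overline Y$ restricts to zero on its lift to $Y$.

\begin{lem}\label{lem:straightcurve}
Let $R$ be an $N$-straight curve and let $\omega$ be as above. Then $R$ is the image of a translate of an elliptic curve in $\overline A$, and one of the following holds.
\begin{enumerate}
\item $R$ is a smooth rational curve and $R\cdot N=4$.
\item $R$ is disjoint from $N$ and is a smooth fibre of a genus one fibration of $\overline X$ whose general fibre is tangent to $\ker\omega$.
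\end{enumerate}
\end{lem}

\begin{proof}
A component $C\subset\overline Y$ of the preimage of $R$ does not generate $\overline A$, so it is a coset of an elliptic curve $C_0$. The coset $\iota(C)$ is equal to $C$ or disjoint from it. In the first case $\iota$ has four fixed points on $C$, and we get (1). In the second case $R\simeq C$ is a fibre of $\overline X\to(\overline Y/C_0)/\iota$, and we get (2).
\end{proof}

\subsection{Archimedean points}
Let $v$ be a real place and let $c$ be complex conjugation. Put
\[
Y^+=\{y\in Y(\CC): cy=y\},\quad Y^-=\{y\in Y(\CC): cy=\iota y\},\quad A^\pm=\{a\in A(\CC): ca=\pm a\}.
\]
The identity component $T^\pm$ of $A^\pm$ is a real torus of dimension $2$. We have $2A^\pm\subset(1\pm c)A(\CC)\subset T^\pm$. The set $Y^\pm$ is empty or a coset of $A^\pm$, and $\delta(Y^\pm)\subset A^\pm$. Moreover, $(X\setminus N)(k_v)$ is the disjoint union of $\pi(Y^+\cap Y^\circ)$ and $\pi(Y^-\cap Y^\circ)$. So each of its connected components is $\pi(\Sigma_v\cap Y^\circ)$, where $\Sigma_v$ is a coset of a torus $T_v\in\{T^+,T^-\}$. For a complex place the same holds with $\Sigma_v=Y(\CC)$ and $T_v=A(\CC)$.

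We call the connected components of $(X\setminus N)(k_\infty)$ the \emph{$N$-pieces}. Each of them is $\pi(\Sigma^\circ)$, where $\Sigma=\prod\Sigma_v$ is a coset of $T=\prod T_v$, and $\Sigma^\circ$ consists of the points with all coordinates in $Y^\circ$. For $y\in\Sigma$ let $T_y\subset T$ be the identity component of the closure of $\ZZ\delta(y)$. We say that $y$ is \emph{generic} if $T_y=T$. A closed set $F\subset X(k_\infty)$ is \emph{$N$-saturated} if for every piece and every $y\in\Sigma^\circ$
\[
\pi(y)\in F\quad\Longrightarrow\quad\pi\bigl((y+T_y)\cap\Sigma^\circ\bigr)\subset F .
\]

\begin{lem}\label{lem:sat}
The closure of $X(k)$ in $X(k_\infty)$ is $N$-saturated. Moreover, for any $N$-saturated set $F$ the following hold.
\begin{enumerate}
\item If an $N$-piece meets the interior of $F$, then it is contained in $F$.
\item If $k=\QQ$ and $F$ contains a real analytic arc in $X\setminus N$ that is not $N$-straight, then $F$ contains the $N$-piece in which the arc lies.
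\item If $R\simeq\PP^1_k$ is a curve on $X$ that is neither contained in $N$ nor $N$-straight, and $R(k)\subset F$, then $F$ contains an $N$-piece.
\end{enumerate}
\end{lem}

\begin{proof}
The closure of $X(k)$ is stable under each map \eqref{eq:mu} wherever that map is regular. Every point of $y+T_y$ is a limit of points $y+n\delta(y)$. This gives the first claim.

If $F$ contains the image of a generic point, then it contains the whole piece. By Kronecker's theorem, a non-generic point $y$ satisfies $\chi(2\delta(y))=1$ for one of the countably many non-trivial characters $\chi$ of $T$. In flat coordinates, each such equation defines locally a real affine hyperplane. Hence the non-generic points form a meagre set, which proves (1). By Baire's theorem and the identity theorem, a connected real analytic submanifold of $\Sigma$ without generic points satisfies one of these equations identically. This proves (2).

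In (3) we have $R(k_\infty)\subset F$ by weak approximation. Lift small connected open subsets of $(R\setminus N)(k_v)$ to sets $\Omega_v\subset\Sigma_v$. If $\prod\Omega_v$ has no generic point, then some $\Omega_v$ lies in a real affine hyperplane. Now $\Omega_v$ is an arc in a real plane or a holomorphic curve in a complex plane. In both cases its tangent direction is constant, because a real hyperplane in $\CC^2$ contains only one complex line. So $R$ is $N$-straight, a contradiction.
\end{proof}

\begin{lem}\label{lem:connected}
Let $X=\Km(A)$ and let $v$ be an archimedean place. Then $(X\setminus E_0)(k_v)$ is connected, and hence so is $X(k_v)$.
\end{lem}

\begin{proof}
We may assume that $v$ is real. Since $2A^\pm\subset T^\pm$ and $T^\pm$ is divisible, every component of $A^\pm$ contains exactly four $2$-torsion points, and they are real. So the components of $(X\setminus N)(k_v)$ correspond bijectively to those of $A^+\sqcup A^-$. The set $N(k_v)$ consists of the circles $E_x(k_v)$, where $x$ is a real $2$-torsion point. The two sides of such a circle belong to the components given by $x+T^+$ and $x+T^-$.

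Consider the graph with these components as vertices and these circles as edges. Write $A(\CC)=\CC^2/\Lambda_A$ and $x=\lambda/2$. As $x$ is real, $\lambda^\pm=\frac12(\lambda\pm c\lambda)$ lie in $\Lambda_A$. Hence $x=x^++x^-$ with $x^\pm=\lambda^\pm/2\in T^\pm[2]$. The edge $x^+$ joins $T^+$ to $x+T^-$, and the edge $x$ joins the latter to $x+T^+$. Thus the graph is connected. All its vertices have even degree, so it stays connected when the edge $0$ is removed.
\end{proof}

\subsection{Symmetric divisors and $2$-torsion points}\label{sub:sym}
Let $X=\Km(A)$ and assume that $\NS(\overline A)=\ZZ L$, with $L$ ample and $L^2=2d$. Put $V=A[2](\overline k)$ and let $\beta$ be the alternating form induced by $L$ on $V$. It is non-degenerate if $d$ is odd, and it has a radical $V_0$ of order $4$ if $d$ is even.

Let $D$ be a symmetric divisor of class $jL$. The function $x\mapsto\operatorname{mult}_xD\bmod 2$ on $V$ is a polynomial of degree at most $2$ with polar form $j\beta$, and every such polynomial arises from some, not necessarily effective, $D$; see \cite[\S 4.7]{BL}. Counting zeros, as in \cite[Prop 2.3]{BGS}, shows that the number of $2$-torsion points of odd multiplicity is
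\begin{equation}\label{eq:odd}
0,\ 8\text{ or }16\ \ (j\text{ even});\qquad 6\text{ or }10\ \ (j,d\text{ odd});\qquad 4,\ 8\text{ or }12\ \ (j\text{ odd},\ d\text{ even}).
\end{equation}

We denote by $(j,m)\in\ZZ\times\ZZ^V$ the class on $\overline X$ whose pull-back to the blow-up of $\overline A$ is $jL-\sum m_xe_x$, where $e_x$ are the exceptional curves. Writing $\one_I$ for the indicator function of $I\subset V$, we have $E_x=(0,-2\cdot\one_x)$. Every divisor on $\overline X$ is a combination of the $E_x$ and of the image of a symmetric divisor. Therefore
\begin{equation}\label{eq:NS}
\NS(\overline X)=\{(j,m): m\bmod 2\text{ has degree at most $2$ and polar form }j\beta\},
\end{equation}
and $(j,m)\cdot(j',m')=djj'-\frac12\sum m_xm'_x$.

\section{K3 surfaces with two Nikulin configurations}\label{sec:two}
In this section $N$ and $N'$ are two distinct Nikulin configurations on $X$, and $B=N\cap N'$ is their set-theoretic intersection. The objects attached to $N'$ are denoted by $Y',A',\pi',\delta'$. We first show how density crosses the curves.

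\begin{lem}\label{lem:cross}
Let $F\subset X(k_\infty)$ be saturated for both $N$ and $N'$. If a connected component $U$ of $(X\setminus B)(k_\infty)$ meets the interior of $F$, then $U\subset F$.
\end{lem}

\begin{proof}
Let $\Omega$ be the union of all $N$-pieces and all $N'$-pieces. The set $U\setminus\Omega$ lies in the finite union of the closed submanifolds $\{x_v\in N,\ x_w\in N'\}$ with $v\neq w$. These have codimension at least $2$, so $U\cap\Omega$ is connected and dense in $U$. By Lemma \ref{lem:sat}(1), every piece is contained in the interior of $F$ or disjoint from it. Hence the interior of $F$ meets $U\cap\Omega$ in a non-empty open and closed subset.
\end{proof}

For the rest of the section assume that $k=\QQ$ and that $N$ and $N'$ have no common component, so that $B$ is finite. Let $Z_1$ be the union of all smooth rational curves $R\subset\overline X$ with $R\cdot N\leq4$ and $R\cdot N'\leq 4$.

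\begin{lem}\label{lem:finite}
The set $Z_1$ is a finite union of curves. It is empty if $\rho(\overline X)=17$.
\end{lem}

\begin{proof}
Suppose that the intersection matrix of the $32$ components of $N+N'$ is negative semi-definite. It is not definite, because $\rho(\overline X)\le20$. So some of these curves support a fibre of a genus one fibration, and all $32$ lie in fibres. This is impossible, since the reducible fibres have at most $24$ components in total.

Hence some combination $D_+-D_-$ of these curves has positive square, where $D_\pm$ are effective without common components. Then $D_+$ or $D_-$ has positive square. The positive part of its Zariski decomposition is nef, big and supported on $N+N'$. The curves in $Z_1$ have bounded degree with respect to it, so by the Hodge index theorem they are finite in number.

A curve in $Z_1$ is not contained in both configurations, say it is not in $N$. Its preimage is a double cover of $\PP^1$ branched in at most four points. Since $\overline Y$ has no rational curves, this is an elliptic curve. Thus $\rho(\overline A)\ge2$.
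\end{proof}

The next lemma takes the place of a transcendence statement.

\begin{lem}\label{lem:key}
A germ of a real or $p$-adic analytic arc in $X\setminus(N\cup N')$ that is both $N$-straight and $N'$-straight is contained in $Z_1$.
\end{lem}

\begin{proof}
Let $\omega$ and $\omega'$ be invariant forms vanishing on the two lifts of the arc. The kernel of $\omega$ is preserved by $\iota$, so it descends to $\overline X\setminus N$. It extends to a saturated invertible subsheaf $\mathcal T$ of the tangent sheaf of $\overline X$. We claim that
\begin{equation}\label{eq:fol}
\mathcal T^{\otimes2}\simeq\mathcal O(-N).
\end{equation}
Let $\xi$ be an invariant vector field spanning $\ker\omega$. Since $\iota_*\xi=-\xi$, the square $\xi^{\otimes2}$ descends to a nowhere vanishing section of $\mathcal T^{\otimes 2}$ on $\overline X\setminus N$. At a fixed point of $\iota$ take formal flat coordinates $(z,w)$ with $\xi=\partial_z$. Then $u=z^2$ and $t=w/z$ are coordinates along the corresponding curve $\{u=0\}$, and
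\[
\xi=z^{-1}(2u\,\partial_u-t\,\partial_t).
\]
The field in brackets generates $\mathcal T$ at the general point of this curve. So $\xi^{\otimes2}$ has a simple pole along it, and \eqref{eq:fol} follows.

In the same way $\omega'$ gives a subsheaf $\mathcal T'$ with $\mathcal T'^{\otimes2}\simeq\mathcal O(-N')$. As $N$ and $N'$ are not linearly equivalent, $\mathcal T\neq\mathcal T'$. The two foliations are therefore tangent only along a proper Zariski closed subset. The arc lies in this subset, hence in an irreducible curve $R$, in which it is Zariski dense. So $R$ is tangent to both foliations, and Lemma \ref{lem:straightcurve} applies to it for both configurations. If $R$ had genus one, both foliations would be tangent to the pencil $|R|$, and they would coincide. Hence $R$ is smooth and rational with $R\cdot N=R\cdot N'=4$.
\end{proof}

\begin{prop}\label{prop:real}
Let $F\subset X(\RR)$ be saturated for both $N$ and $N'$. Let $x\in F\setminus(N\cup Z_1)$ be a point that is not $N$-torsion. Then $F$ contains the connected component $U$ of $x$ in $X(\RR)$.
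\end{prop}

\begin{proof}
Write $x=\pi(y)$. Since $\delta(y)$ has infinite order, $T_y\neq0$. The image of a short segment through $y$ in $y+T_y$ is an $N$-straight arc $\gamma\subset F\cap U$ that avoids $N\cup Z_1$.

The arc is not contained in a component $R$ of $N'$. Otherwise $R$ would be $N$-straight, so $R\cdot N=4$ by Lemma \ref{lem:straightcurve}, and $R\cdot N'=-2$ would give $R\subset Z_1$. Hence a subarc of $\gamma$ avoids $N'$. By Lemma \ref{lem:key} this subarc is not $N'$-straight. By Lemma \ref{lem:sat}(2), $F$ contains an $N'$-piece inside $U$. As $B$ is finite, $U\setminus B$ is connected and dense in $U$, and we conclude by Lemma \ref{lem:cross}.
\end{proof}

Let $Z$ be the union of $N$, $N'$, $Z_1$ and the finitely many rational $N$-torsion points.

\begin{thm}\label{thm:twoconf}
Let $X$ be a K3 surface over $\QQ$ with two Nikulin configurations that have no common component.
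\begin{enumerate}
\item If $X(\QQ)$ is not dense in a connected component of $X(\RR)$, then all but finitely many rational points of that component lie on $Z_1$.
\item Let $P\in X(\QQ)\setminus Z$, let $U$ be its connected component in $X(\RR)$, and let $S$ be a finite set of primes. Then the closure $\mathcal X$ of $X(\QQ)$ in $X(\RR)\times\prod_{p\in S}X(\QQ_p)$ contains $U\times W$ for some neighbourhood $W$ of $P$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), apply Proposition \ref{prop:real} to the closure of $X(\QQ)$, and then again with $N$ and $N'$ exchanged. A rational point of the component then lies on $Z_1$, or in $B$, or is torsion for one of the two configurations. We prove (2) in three steps.

\emph{Step 1: The real place.} Fix $y_0\in Y(\overline\QQ)$ above $P$. The Galois group permutes $y_0$ and $\iota y_0$ through a character $\varepsilon$ with values $\pm1$. Let $A_p$ be the group of $\QQ_p$-points of the twist of $A$ by $\varepsilon$. It is a compact $p$-adic Lie group containing $\delta(y_0)$, and $a\mapsto\pi(y_0+a)$ identifies a neighbourhood of $0$ in $A_p$ with a neighbourhood of $P$ in $X(\QQ_p)$.

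Consider a point of $\mathcal X$ of the form $(\pi(y),\pi(y_S))$, with $y\in Y^\pm$, $y_S\in\prod_{p\in S}(y_0+A_p)$ and all coordinates in $Y^\circ$. Let $C$ be the closure of $\ZZ\cdot(\delta(y),\delta(y_S))$ in $A^\pm\times\prod A_p$. Using the maps \eqref{eq:mu} we get
\begin{equation}\label{eq:move}
(\pi(y+a),\pi(y_S+a_S))\in\mathcal X\qquad\text{for }(a,a_S)\in C,
\end{equation}
as long as all coordinates stay in $Y^\circ$. The identity component of $C$ maps trivially to the profinite group $\prod A_p$, and it maps onto $T_y$. So it equals $T_y\times 0$.

It follows that $\{x\in X(\RR):(x,P)\in\mathcal X\}$ is $N$-saturated. By symmetry it is $N'$-saturated. Proposition \ref{prop:real} gives $U\times\{P\}\subset\mathcal X$.

\emph{Step 2: Two $p$-adic flows.} For $p\in S$, the map
\[
z(\pi(y_0+a))=\log\delta(y_0+a)=\log\delta(y_0)+2\log a
\]
is an analytic chart of $X(\QQ_p)$ at $P$, with values in the Lie algebra of $A_p$. We have $z(P)\neq0$, because $P$ is not $N$-torsion. For $\lambda\in\QQ_p$ close to $1$ let $f_\lambda$ be the map $z\mapsto\lambda z$, defined near $P$. The configuration $N'$ gives in the same way a chart $z'$ and maps $f'_\lambda$.

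Let $x\in U\setminus(N\cup N')$ be a point whose lifts to $Y$ and to $Y'$ are both generic. Such points are dense in $U$ by Baire's theorem. Put $F_x=\{Q:(x,Q)\in\mathcal X\}$, so that $P\in F_x$. We claim that if $Q=(Q_p)\in F_x$ is close to $P$ and all $\lambda_p$ are close to $1$, then $(f_{\lambda_p}(Q_p))$ and $(f'_{\lambda_p}(Q_p))$ belong to $F_x$. Here the meaning of ``close'' does not depend on $x$.

Choose an even integer $m>0$ such that, for each $p\in S$, the group $mA_p$ lies in a subgroup isomorphic to $\ZZ_p^2$. Write $x=\pi(y)$ and $Q_p=\pi(y_p)$. The group $C$ contains $T^\pm\times0$, and $m\delta(y)\in T^\pm$. So $C$ contains $(0,(m\delta(y_p))_p)$. By the Chinese remainder theorem it contains $0\times\prod_p\ZZ_p\cdot m\delta(y_p)$. Adding $t\cdot m\delta(y_p)$ to $y_p$, for small $t\in\ZZ_p$, multiplies $z$ by $1+2mt$. The claim for $f$ now follows from \eqref{eq:move}, and the proof for $f'$ is the same.

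\emph{Step 3: The flows fill a neighbourhood.} Fix $p\in S$. The arc $\gamma(\lambda)=f_\lambda(P)$ is $N$-straight. Let $\eta'$ be the Euler vector field of the chart $z'$, which generates the maps $f'_\nu$. Suppose that $\eta'$ and the velocity of $\gamma$ are linearly dependent for all $\lambda$ near $1$. Then the two coordinates of $z'(\gamma(\lambda))$ are power series with zero Wronskian, so they are linearly dependent. Thus $\gamma$ is $N'$-straight, and Lemma \ref{lem:key} contradicts $P\notin Z_1$.

So the two vectors are independent at some $\lambda_0$ as close to $1$ as we wish. The map
\[
(\lambda,\nu)\mapsto f_{1/\lambda_0}\circ f'_\nu\circ f_\lambda(P)
\]
sends $(\lambda_0,1)$ to $P$ and has invertible differential there. Hence it maps a small neighbourhood of $(\lambda_0,1)$ onto a neighbourhood $W_p$ of $P$. By Step 2, the set $W=\prod W_p$ lies in $F_x$ for a dense set of $x\in U$. As $\mathcal X$ is closed, $U\times W\subset\mathcal X$.
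\end{proof}

\section{Principal polarisation}\label{sec:pp}
For Jacobians the second configuration is classical. Together with Theorem \ref{thm:twoconf}, the next proposition proves cases (1) and (2) of Theorem \ref{thm:B}.

\begin{prop}\label{prop:tropes}
Let $X$ be the minimal resolution of a quartic with sixteen nodes, or let $X=\Km(Y)$ for a $2$-covering $Y$ of the Jacobian of a genus $2$ curve. Let $N$ be the exceptional divisor. Then $X$ has a Nikulin configuration $N'$ such that every component of either configuration has intersection number $6$ with the other configuration. The set $Z_1$ is empty unless the associated genus $2$ curve is geometrically bielliptic.
\end{prop}

\begin{proof}
In both cases $\overline X$ is the Kummer surface of a Jacobian $(\overline A,\Theta)$, and the class $H$ that pulls back to $2\Theta$ is Galois invariant. For the quartic, $H$ is the hyperplane class. Each of the sixteen symmetric translates of $\Theta$ contains six $2$-torsion points, each such point lies on six translates, and two translates meet transversally in two $2$-torsion points \cite[\S 10.2]{BL}. So their images, the tropes, are disjoint smooth rational curves. Their sum $N'$ has class $8H-3N$ and is the only effective divisor in this class. Hence it is defined over $k$.

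The components of $N$ and $N'$ do not lie in $Z_1$. As in Lemma \ref{lem:finite}, any other curve $R\subset Z_1$ is the image of an elliptic curve $C\subset\overline A$, and $R\cdot N=4$. Then $0\le R\cdot N'=8\,\Theta\cdot C-12\le4$. This forces $\Theta\cdot C=2$, so $\Theta$ is a double cover of an elliptic curve.
\end{proof}

\begin{thm}\label{thm:jac}
Let $A$ be the Jacobian of a genus $2$ curve over $k$ and let $X=\Km(A)$. Then $X(k)$ is dense in $X(k_\infty)$.
\end{thm}

\begin{proof}
The curve $E_0\simeq\PP^1_k$ satisfies $E_0\cdot N'=6$, so it is not $N'$-straight. By Lemma \ref{lem:sat}(3) the closure of $X(k)$ contains an $N'$-piece. Since $B$ is finite, $(X\setminus B)(k_\infty)$ is dense in $X(k_\infty)$, and it is connected by Lemma \ref{lem:connected}. Now apply Lemma \ref{lem:cross}.
\end{proof}

The remaining principally polarised surfaces are geometrically products. For them we use the pencil of cubics from \cite{KW,Gv}.

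\begin{cor}\label{cor:pp}
Let $A$ be a principally polarised abelian surface over $\QQ$ and let $X=\Km(A)$. If $X(\QQ)$ is Zariski dense, then it is dense in $X(\RR)$.
\end{cor}

\begin{proof}
By \cite[Thm 3.1]{GGR}, $A$ is a Jacobian, a product of two elliptic curves over $\QQ$, or the Weil restriction of an elliptic curve over a quadratic field $K$. The first case is Theorem \ref{thm:jac} and the second is \cite[Thm 5.1]{Gv}.

In the third case $\overline A$ is the product of two conjugate curves $y_i^2=g_i(x_i)$, with $\deg g_i=3$. The function $t=y_1/y_2$ defines a fibration of $\overline X$ whose general fibre is the plane cubic $g_1(x_1)=t^2g_2(x_2)$. The Galois group sends $t$ to $t^{\pm1}$, so the fibration is defined over $\QQ$. The curve $E_{(a,b)}$ is horizontal when $a$ and $b$ are both zero or both non-zero.

Let $D$ be an ample divisor on $X$, of degree $n$ on the fibres, and let $F$ be the closure of $X(\QQ)$. The torsion of elliptic curves over $\QQ$ is uniformly bounded \cite{Ma77}. Hence, for $P\in X(\QQ)$ outside a proper Zariski closed set, the fibre $C_P$ through $P$ is smooth and $nP-D|_{C_P}$ has infinite order. Then $C_P(\QQ)$ is infinite, and $F$ contains the component of $C_P(\RR)$ through $P$. Since $C_P$ has genus one and meets $N$, no arc of it is $N$-straight. By Lemma \ref{lem:sat}(2), $F$ contains every $N$-piece met by this component.

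In particular $F$ contains a piece. If a piece in $F$ borders a horizontal curve $E_x$, choose $P$ in that piece close to a general real point of $E_x$. The real fibre through $P$ crosses $E_x$, so $F$ also contains the piece on the other side.

It remains to check that the horizontal edges connect the graph from the proof of Lemma \ref{lem:connected}. If $K$ is imaginary, then $A^+$ and $A^-$ are connected, and they are joined by $E_0$. If $K$ is real, the real roots of $g_1$ and $g_2$ cut the $(x_1,x_2)$-plane into a chessboard with at least two rows and two columns. The pieces correspond to the squares on which $g_1g_2>0$. These are connected through the interior corners, which correspond to the real points $(a,b)$ with $a,b\ne0$.
\end{proof}

\section{$(1,d)$ polarisation with $d$ not divisible by $4$}\label{sec:pell}
From now on $\NS(\overline A)=\ZZ L$ with $L^2=2d$, and we use the notation of Section \ref{sub:sym}. The curve $\Gamma$ below is that of \cite{BS} and \cite[\S 6]{Bau}, and its image on $\Km(A)$ is the curve of \cite[Thm 1]{RS}. We include its short construction. Together with Theorem \ref{thm:twoconf} and Lemma \ref{lem:finite}, the proposition proves case (3) of Theorem \ref{thm:B}.

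\begin{prop}\label{prop:pell}
Assume that $4\nmid d$ and that $2d$ is not a square. Let $Y$ be a $2$-covering of $A$. Then $X=\Km(Y)$ has a Nikulin configuration $N'$ with no component in common with the exceptional divisor $N$.
\end{prop}

\begin{proof}
Take positive integers $l,n$ with $l^2-2dn^2=1$. The totally symmetric line bundle of class $2nL$ has $2dn^2+2=l^2+1$ independent even sections \cite[Cor 4.6.6]{BL}. For an even section, vanishing to order $2l$ at $0$ amounts to $1+3+\dots+(2l-1)=l^2$ linear conditions. So there is an effective divisor $D$ of class $2nL$ with $\operatorname{mult}_0D\ge2l>2n\sqrt{2d}$. Some component $\Gamma$ of $D$, of class $jL$ and with multiplicities $m_x$ at the $2$-torsion points, then satisfies
\[
\Gamma^2=2dj^2<m_0^2 .
\]
No other irreducible curve has the same class and the same multiplicity at $0$, as the two would have intersection number at least $m_0^2$. Hence $\Gamma$ is symmetric and defined over $k$.

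The image $R$ of $\Gamma$ on $\Km(A)$ has class $(j,m)$ and negative square. So it is a smooth rational curve of square $-2$, that is,
\[
(m_0^2-2dj^2)+\sum_{x\neq0}m_x^2=4 .
\]
Thus $m_x\in\{0,1\}$ for $x\neq 0$, and at most four of all the $m_x$ are odd. By \eqref{eq:odd}, either none is odd, or exactly four are odd and $j$ is odd. In the second case $m_0$ is odd and $m_0^2-1=2dj^2$, which gives $4\mid d$. Therefore $m_x=0$ for all $x\ne0$.

Let $X_0$ be obtained from $\Km(A)$ by contracting the fifteen curves $E_x$ with $x\neq0$. The map $\delta$ induces an \'etale map from the blow-up of $Y$ at $\operatorname{Fix}(\iota)$ to the blow-up of $A$ at $0$. It commutes with the involutions and preserves stabilisers, except above the non-zero $2$-torsion points. So it descends to a finite morphism $X\to X_0$ of degree $16$ that is \'etale over the smooth locus. The curve $R$ lies in that locus and is geometrically simply connected. Its preimage $N'$ consists of sixteen disjoint smooth rational curves. None of them lies in $N$, since $N$ maps to $E_0$.
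\end{proof}

\begin{cor}\label{cor:pell}
If $4\nmid d$ and $2d$ is not a square, then $\Km(A)(k)$ is dense in $\Km(A)(k_\infty)$.
\end{cor}

\begin{proof}
The abelian surface attached to $N'$ has geometric Picard number one, so there are no $N'$-straight curves. Since $E_0\not\subset N'$, the proof of Theorem \ref{thm:jac} applies.
\end{proof}

\begin{rem}
Suppose that the Galois group permutes the components of $N$ transitively. Then $\Pic(X)\otimes\QQ$ has an orthogonal basis with squares $4d$ and $-32$. It has no non-zero isotropic vector when $2d$ is not a square, so $X$ has no genus one fibration over $k$.
\end{rem}

\section{$(1,d)$ polarisation with an even $d$}\label{sec:even}
If $4\mid d$, the curve $\Gamma$ can pass through four $2$-torsion points, and if $2d$ is a square, Pell's equation has no solution in positive integers. For $X=\Km(A)$ we can use the additional Galois invariant classes instead.

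\begin{prop}\label{prop:fourier}
Let $d$ be even. Then $X=\Km(A)$ has a Nikulin configuration $N'$ that contains none of the curves $E_y$ with $y\neq0$.
\end{prop}

\begin{proof}
Put $\Lambda=\NS(\overline X)$. The function $\one_{V_0}$ is quadratic modulo $2$ with polar form $\beta$. So by \eqref{eq:NS}, $(j,m)\in\Lambda$ if and only if $m-j\one_{V_0}$ is an affine function modulo $2$.

Let $G\subset\GL(V)$ be the stabiliser of $V_0$. Its orbits on $V$ are $\{0\}$, $V_0\setminus\{0\}$ and $V\setminus V_0$. It acts on $\Lambda$ by permuting the coordinates $m_x$, and the Galois group acts on $\Lambda$ through $G$. The group $G$ fixes the class $\alpha=(2n,\one_V)$, which is ample for large $n$. Hence $G$ preserves the ample cone.

\emph{Step 1: A Fourier transform.} Choose a non-degenerate alternating form $\langle\ ,\ \rangle$ on $V$ for which $V_0$ is Lagrangian, and put $\chi_x=(-1)^{\langle x,\cdot\rangle}$. The map
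\[
\Phi(j,m)=\Bigl(j,\ \tfrac14\sum_xm_x\chi_x\Bigr)
\]
is an isometric involution of $\Lambda\otimes\QQ$ that fixes $(1,\one_{V_0})$. For $g\in G$ we have $g\Phi=\Phi g^*$, where $g^*\in G$ is defined by $\langle g^*x,gy\rangle=\langle x,y\rangle$.

Let $M\subset\Lambda$ be the sublattice of index $2$ given by $\sum m_x\equiv0\pmod4$, and let $e=(0,2\cdot\one_0)$. Then $\Lambda=M\cup(e+M)$. The vectors
\[
(1,\one_{V_0}),\qquad(0,\,2\cdot\one_0\pm2\cdot\one_x),\qquad\bigl(0,\tfrac12(\chi_0\pm\chi_x)\bigr)\qquad(x\in V)
\]
lie in $M$, include $2e$, and generate $\Lambda$ together with $e$. So they generate $M$. The map $\Phi$ permutes them, hence $\Phi(M)=M$. The vector $u=\Phi(e)=(0,\frac12\one_V)$ satisfies
\[
2u\in M,\qquad u\cdot M\subset\ZZ,\qquad u^2=-2,\qquad u\cdot e=-\tfrac12 .
\]

\emph{Step 2: A reflection.} We claim that there is a $G$-invariant vector $w\in u+e+M$ with $w^2=1$. Write $2w=(j,m)$, where $m$ takes the values $a,b,c$ on the three orbits. The equation becomes
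\begin{equation}\label{eq:quadric}
2dj^2-a^2-3b^2-12c^2=8 .
\end{equation}
The vector $2(u+e)$ corresponds to $(j,a,b,c)=(0,5,1,1)$, and every vector with all coordinates divisible by $4$ lies in $M$. So it is enough to find an integral solution congruent to $(0,5,1,1)$ modulo $8$.

We use the following theorem \cite[Ch.~9, Thm 1.5]{Ca}: if a non-degenerate indefinite integral quadratic form in at least four variables represents a non-zero integer over every $\ZZ_p$, then it does so over $\ZZ$, and the solution can be chosen arbitrarily close to given local solutions at finitely many primes.

For $p>3$, equation \eqref{eq:quadric} is soluble over $\ZZ_p$ with $j=0$, as the remaining ternary form is unimodular. For $p=3$ take $j=b=c=0$ and $a^2=-8$. For $p=2$ take $j=0$, $b=c=1$ and $a^2=-23$. Since $-23\equiv9\pmod{16}$, there is such an $a\in\ZZ_2$ with $a\equiv5\pmod8$. This proves the claim.

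Let $s(v)=v-2(v\cdot w)w$ be the reflection in $w$. It commutes with $G$. It preserves $M$, because $w\cdot M\subset\ZZ$ and $2w\in M$. As $2u\cdot w$ is an odd integer, $s(u)\in u-w+M=e+M$. Therefore $s\Phi$ preserves both $M$ and $e+M$, so it is an isometry of $\Lambda$.

\emph{Step 3: The configuration.} Choose the sign so that $\psi=\pm s\Phi$ preserves the positive cone. The class $\psi(\alpha)$ is $G$-invariant and is not orthogonal to any class of square $-2$. The Weyl group acts simply transitively on the chambers of the positive cone \cite[Ch.~8]{Huy}, so it has a unique element $\tau$ for which $\tau\psi(\alpha)$ is ample. By uniqueness, $\tau$ commutes with $G$.

The isometry $\varphi=\tau\psi$ preserves the ample cone, so it permutes the classes of smooth rational curves. Hence the classes $\varphi(E_x)$ are represented by sixteen disjoint smooth rational curves. Since $g\varphi(E_x)=\varphi(E_{g^*x})$, their sum $N'$ is $G$-invariant, and so it is defined over $k$.

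Suppose that $\varphi(E_x)=E_y$ with $y\neq0$. Then $y$ and the linear form $\ell=\langle x,\cdot\rangle$ have the same stabiliser in $G$. Comparing the sizes of the orbits, we see that $\ell\ne0$, and that $y\in V_0$ if and only if $\ell$ vanishes on $V_0$. If $y\in V_0$, its stabiliser maps onto $\GL(V/V_0)$, so it fixes no non-zero linear form on $V/V_0$. If $y\notin V_0$, its stabiliser maps onto $\GL(V_0)$, so it does not fix $\ell|_{V_0}$. In both cases we reach a contradiction.
\end{proof}

We can now complete the proof of Theorem \ref{thm:A}.

\begin{thm}\label{thm:rankone}
Let $A$ be an abelian surface over $k$ of geometric Picard number one and let $X=\Km(A)$. Then $X(k)$ is dense in $X(k_\infty)$.
\end{thm}

\begin{proof}
For odd $d$ this is Corollary \ref{cor:pell}. Let $d$ be even and take $N'$ from Proposition \ref{prop:fourier}. Then $B=N\cap N'$ lies in the union of $E_0$ and a finite set, so $(X\setminus B)(k_\infty)$ is connected by Lemma \ref{lem:connected}. By Lemma \ref{lem:cross}, it is enough to show that the closure of $X(k)$ has non-empty interior.

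This property depends only on the $k$-isogeny class of $A$, because an isogeny induces a generically \'etale rational map of Kummer surfaces. If $p^2\mid d$ for a prime $p$, then the $p$-torsion of the kernel of the polarisation is Galois stable and isotropic. The quotient by it is $(1,d/p^2)$ polarised. So we may assume that $d$ is squarefree. If $d\neq2$, then Corollary \ref{cor:pell} applies.

Let $d=2$. There is a pencil of symmetric curves of class $L$ with base locus $V_0$, and it induces a genus one fibration of $X$ with fibre class $f=(1,\one_{V_0})$, see \cite{Ba}. The curves $E_x$ are sections for $x\in V_0$ and are vertical otherwise. We take $E_0$ as the zero section. Every curve of class $L$ is irreducible, so every fibre has exactly one component outside $N$. Hence the vertical curves span the same space as $f$ and the twelve $E_x$ with $x\notin V_0$.

Since $f$ and the sixteen $E_x$ form a basis of $\NS(\overline X)\otimes\QQ$, the Shioda--Tate isomorphism shows that the three sections $E_x$ with $x\in V_0\setminus\{0\}$ are independent in the Mordell--Weil group. Their sum is therefore a section $R\simeq\PP^1_k$ that is not contained in $N$. It is not $N$-straight, because $\overline A$ is simple. Lemma \ref{lem:sat}(3) finishes the proof.
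\end{proof}

Two families of Kummer surfaces are not covered by our results. The first consists of the surfaces $\Km(A)$ where $A$ has geometric Picard number at least $2$ and no principal polarisation. The second consists of the surfaces $\Km(Y)$ not listed in Theorem \ref{thm:B}. The simplest test case is a $2$-covering $Y$ of a $(1,4)$ polarised surface whose sixteen fixed points form one Galois orbit, where neither of our constructions applies. Does $\Km(Y)$ then have a dominant rational self-map over $\QQ$ that is not induced by a self-map of $Y$?

\end{document}
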